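\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf 1}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\Max}{\mathscr M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\eps}{\varepsilon}

\title{A Tidal Focusing Estimate and Uniform Bounds for the\\
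Gravitational Vlasov--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spatial density and the force field of every compactly
supported classical solution of the three-dimensional Vlasov--Poisson system
are bounded uniformly in time. The interaction may be attractive, and no
smallness or symmetry is assumed. At large times the density is at most an
absolute constant times $(\norm{f_0}_{L^1}\norm{f_0}_{L^\infty})^2$, which is
sharp in the gravitational case. The method is to estimate the measure of the
set of velocities whose backward characteristics are focused by the tidal
field. It also gives a short proof of global existence and the bound
$O(t^{3/13})$ for the velocity support.
\end{abstract}

\section{Introduction}\label{sec:introduction}

\subsection{Background and previous results}

A galaxy, like a dilute plasma, can be described by a phase-space density
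$f=f(t,x,v)\ge0$ which is transported by the force that it generates. For
$t\ge0$ and $x,v\in\R^3$, the resulting Vlasov--Poisson system is
\begin{equation}\label{eq:VP}
\begin{aligned}
 &\partial_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=0,
 \qquad f|_{t=0}=f_0,\\
 &\rho(t,x)=\int_{\R^3}f(t,x,v)\dd v,\\
 &E(t,x)=\frac{\gamma}{4\pi}\int_{\R^3}
 \frac{x-y}{\abs{x-y}^3}\rho(t,y)\dd y.
\end{aligned}
\end{equation}
Here $\gamma=-1$ in the gravitational case and $\gamma=1$ in the repulsive
case. Our results hold for both signs, but their main interest is for
$\gamma=-1$. We assume that
\begin{equation}\label{eq:data}
 0\le f_0\in C_c^1(\R^3_x\times\R^3_v),\qquad f_0\not\equiv0,
\end{equation}
and we write
\[
 R_f(t):=\sup\bigl\{\abs v:(x,v)\in\supp f(t)\bigr\}.
\]
Pfaffelmoser \cite{Pfaffelmoser}, Lions and Perthame \cite{LionsPerthame},
and Schaeffer \cite{SchaefferGlobal} proved that such data have global
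classical solutions; see also \cite{ReinSurvey}. Their estimates grow with
time. They therefore leave a basic question unanswered: can a
self-gravitating cloud collapse in infinite time, in the sense that
$\norm{\rho(t)}_{L^\infty}$ or $\norm{E(t)}_{L^\infty}$ is unbounded?

Such a collapse is impossible for spherically symmetric solutions
\cite{Batt,ReinSurvey} and for small solutions \cite{BardosDegond}. For
general data the conservation laws bound $\rho$ in $L^1\cap L^{5/3}$, which
does not suffice to bound $E$. Pointwise estimates have been obtained from
the inequality $\rho\le CR_f^3$ and a growth estimate for $R_f$; see
\cite{Horst,PallardJDE,SchaefferAsymptotic}. As far as we know, the best such
estimate in the gravitational case has order $t^{2/3}$ up to logarithms. It
allows the density to grow quadratically.

Much more is known in the repulsive case, because of the decay estimates of
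Illner and Rein \cite{IllnerRein} and Perthame \cite{Perthame}. Following
\cite{PallardKRM,ChenLi} and other works, Wang \cite{WangGrowth} proved
\[
 R_f(t)\le C(1+t)^{2/21}\log^{4/21}(2+t)\qquad(\gamma=1)
\]
by means of a corrected energy along individual characteristics. He then
showed that $R_f$ is bounded when $\gamma=1$ \cite{WangUniform}. These
arguments use the decay of the potential energy. That decay fails when
$\gamma=-1$, since there are steady states.

We show here that infinite-time collapse does not occur. We reverse the usual
order of the estimates: the density is bounded first, with no information on
the velocities, and the velocity support is treated afterwards.

\subsection{Main results}

Three norms of the initial datum will be used:
\[
 M:=\norm{f_0}_{L^1(\R^6)},\qquad
 F:=\norm{f_0}_{L^\infty(\R^6)},\qquad
 A:=\int_{\R^3}\sup_{v\in\R^3}f_0(x,v)\dd x.
\]

\begin{theorem}[Uniform density and field bounds]\label{thm:main}
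There is an absolute constant $C_*$ with the following property. Let
$\gamma=\pm1$, let $f_0$ satisfy \eqref{eq:data}, and let $f$ be the
classical solution of \eqref{eq:VP}. Then, for every $t>0$,
\begin{align}
 \norm{\rho(t)}_{L^\infty(\R^3)}
 &\le C_*\left(\frac{A}{t^3}+M^2F^2\right),\label{eq:main-density}\\
 \norm{E(t)}_{L^\infty(\R^3)}
 &\le C_*\left(\frac{M^{1/3}A^{2/3}}{t^2}+M^{5/3}F^{4/3}\right).
 \label{eq:main-field}
\end{align}
In particular,
\begin{equation}\label{eq:main-uniform}
 \sup_{t\ge0}\bigl(\norm{\rho(t)}_{L^\infty}
 +\norm{E(t)}_{L^\infty}\bigr)<\infty.
\end{equation}
\end{theorem}

\begin{remark}[Sharpness]
The limiting bound $C_*M^2F^2$ involves only two conserved quantities. It is
independent of the energy and of the size of the initial support. For
$\gamma=-1$ it is optimal up to the constant. Indeed, the system is invariant
under
\[
 f(t,x,v)\longmapsto
 \lambda^{-1}\ell^{-3}f\bigl(\lambda t,\,x/\ell,\,v/(\lambda\ell)\bigr),
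 \qquad \lambda,\ell>0,
\]
which multiplies $M$, $F$, and $\sup\rho$ by $\lambda^2\ell^3$,
$\lambda^{-1}\ell^{-3}$, and $\lambda^2$, respectively. Rescaling one
compactly supported $C^1$ polytrope \cite{BFH} gives, for every pair $(M,F)$,
a steady state with $\norm\rho_{L^\infty}=cM^2F^2$, where $c>0$ is fixed.
The idea that the maximal phase-space density limits the concentration of a
galaxy in equilibrium is familiar from Tremaine and Gunn
\cite{TremaineGunn}. Theorem~\ref{thm:main} gives such a limit with no
equilibrium assumption.
\end{remark}

A localized version of the proof controls the fastest particles.

\begin{theorem}[Velocity support]\label{thm:velocity}
Under the assumptions of Theorem~\ref{thm:main}, there is $C=C(f_0)$ such
that
\begin{equation}\label{eq:velocity}
 R_f(t)\le C(1+t)^{3/13}\qquad\text{for every }t\ge0.
\end{equation}
\end{theorem}

The method also shows that the density can remain large only where mass
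remains concentrated.

\begin{corollary}[Localization and uniform dispersion]\label{cor:dispersion}
Under the same assumptions, the following statements hold.
\begin{enumerate}
\item[\textup{(i)}] There are an absolute constant $C_*$ and a constant
$C=C(f_0)$ such that, for $t\ge1$ and $x\in\R^3$,
\[
 \rho(t,x)\le C_*F^2
 \left(\int_{\abs{y-x}\le\sqrt t}\rho(t,y)\dd y\right)^2+Ct^{-1/4}.
\]
\item[\textup{(ii)}] As $t\to\infty$, one has
$\norm{\rho(t)}_{L^\infty}+\norm{E(t)}_{L^\infty}\to0$ if and only if
\begin{equation}\label{eq:vanishing}
 \sup_{x\in\R^3}\int_{\abs{y-x}\le1}\rho(t,y)\dd y\longrightarrow0.
\end{equation}
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem~\ref{thm:velocity} is new only for $\gamma=-1$, in view of
\cite{WangUniform}. We do not claim that its exponent is sharp, and we do not
decide whether $R_f$ is bounded in the gravitational case. Nor do we prove the
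conjectured $t^{-3}$ decay of the density for large repulsive solutions. Weak
notions of dispersion such as \eqref{eq:vanishing} are studied in
\cite{CCSS}.
\end{remark}

\subsection{The focusing mechanism and proof strategy}

Fix $(t,x)$. Let $Y(\tau,v)$ be the position at time $t-\tau$ of the
characteristic that arrives at $x$ with velocity $v$ at time $t$. For free
transport, $v\mapsto Y(t,v)$ is a dilation by the factor $t$, and therefore
$\rho(t,x)\le At^{-3}$. Bardos and Degond \cite{BardosDegond} showed that this
argument survives when $\norm{\nabla_xE}_{L^\infty}$ is small and decays. For
large data it can be used on short time intervals; see \cite{Nguyen}. On long
intervals the tidal field $\nabla_xE$ can focus the characteristics, and the
map need not be injective.

We impose the smallness condition on each characteristic separately. Let $g$
be a fixed multiple of the Hardy--Littlewood maximal function of
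$\abs{\nabla_xE}$, and define the \emph{focusing integral}
\begin{equation}\label{eq:Gamma}
 \Gamma(\tau,v):=\int_0^\tau
 \sigma\,g\bigl(t-\sigma,Y(\sigma,v)\bigr)\dd\sigma.
\end{equation}
On the set where $\Gamma(\tau,\cdot)\le1/6$, the map $Y(\tau,\cdot)$ expands
distances by at least $\tau/2$. The velocities that stay in this set until
$\tau=t$ contribute at most $8At^{-3}$ to the density.

Every other velocity accumulates the amount $1/6$ of focusing \emph{while it
still belongs to this set}. During that period the change of variables
$y=Y(\tau,v)$ is available. The measure of these velocities can consequently
be estimated by $L^p$ norms of $g$, hence of $\rho$. If $r$ is a bound for the
density at earlier times, this measure is at most $C_*Mr^{1/2}$, however long
the time interval is. The resulting inequality
\[
 \rho(t,x)\le8At^{-3}+C_*MFr^{1/2}
\]
is sublinear in $r$ and gives Theorem~\ref{thm:main}.

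The use of a maximal function integrated along trajectories to obtain a
Lipschitz estimate off a small set is due to Crippa and De Lellis
\cite{CrippaDeLellis}. It was applied to weak solutions of \eqref{eq:VP} in
\cite{BBC}. In those works the exceptional set is measured in the whole phase
space, where the compression of the flow is controlled in advance. Here it is
measured in a single velocity fibre, and the necessary bound on the
compression comes from the Lipschitz estimate itself. The separate treatment
of short and long backward times has a precedent in \cite{LionsPerthame}.

\paragraph{Notation and organization.}
We write $C_*$ for absolute constants and $C,c$ for positive constants that
may depend on $f_0$. Their values can vary between occurrences. The closed
ball with center $x$ and radius $L$ is $B(x,L)$, and $B(x,\infty)=\R^3$.

Section~\ref{sec:framework} proves the focusing estimate.
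Section~\ref{sec:closing} deduces Theorem~\ref{thm:main} from it.
Section~\ref{sec:local} localizes the argument in a backward cone, and
Section~\ref{sec:velocity} proves Theorem~\ref{thm:velocity} and
Corollary~\ref{cor:dispersion}.

\section{The focusing framework}\label{sec:framework}

Denote by $(X(s;t,x,v),V(s;t,x,v))$ the solution of
\[
 \dot X=V,\qquad \dot V=E(s,X),\qquad (X,V)|_{s=t}=(x,v).
\]
A \emph{characteristic of the support} is one with
$(X(s),V(s))\in\supp f(s)$ for one, and hence every, $s$.

\subsection{Known estimates and the tidal majorant}

We use the following standard facts \cite[Section~1]{ReinSurvey}. On each
compact time interval, $f$ and $\rho$ are $C^1$ and compactly supported.
Thus $E$ and $\nabla_xE$ are bounded and uniformly continuous there. The flow
preserves phase-space volume, and $f$ is constant along it. In particular,
$\norm{\rho(t)}_{L^1}=M$ and $0\le f\le F$. Splitting the integral defining
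$E$ at a suitable radius gives
\begin{equation}\label{eq:E-interpolation}
 \norm{E(t)}_{L^\infty}\le C_*M^{1/3}\norm{\rho(t)}_{L^\infty}^{2/3}.
\end{equation}
For both signs, conservation of energy implies
\begin{equation}\label{eq:kinetic}
 \sup_{t\ge0}\iint\abs v^2f(t,x,v)\dd x\dd v\le C.
\end{equation}
This last bound is needed only in Section~\ref{sec:velocity}.

Let $\Max$ be the centered Hardy--Littlewood maximal operator on $\R^3$, and
set
\[
 g(t,\cdot):=8\,\Max\bigl(\abs{\nabla_xE(t,\cdot)}\bigr).
\]

\begin{lemma}[Tidal majorant]\label{lem:majorant}
The function $g$ is continuous, and for all $t\ge0$ and $x,y\in\R^3$,
\begin{equation}\label{eq:two-point}
 \abs{E(t,x)-E(t,y)}\le\abs{x-y}\bigl(g(t,x)+g(t,y)\bigr).
\end{equation}
If $1<q<\infty$, $0\le\beta<3$, $L>0$, and $x\in\R^3$, then
\begin{equation}\label{eq:weighted-CZ}
 \int g(t,y)^q\left(1+\frac{\abs{y-x}}L\right)^{-\beta}\dd y
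 \le C_{q,\beta}
 \int\rho(t,y)^q\left(1+\frac{\abs{y-x}}L\right)^{-\beta}\dd y,
\end{equation}
where $C_{q,\beta}$ depends only on $q$ and $\beta$.
\end{lemma}

\begin{proof}
The operator $\Max$ commutes with translations and satisfies
$\norm{\Max u-\Max u'}_{L^\infty}\le\norm{u-u'}_{L^\infty}$. Hence $g$
inherits uniform continuity from $\nabla_xE$ on compact time intervals.

Put $d=\abs{x-y}>0$. Integration along rays shows that the mean of
$\abs{E(t,\cdot)-E(t,x)}$ over $B(x,d)$ is at most
$d\,\Max(\abs{\nabla_xE(t)})(x)$. The same holds with $y$ in place of $x$.
Both balls contain $B((x+y)/2,d/2)$. Comparing $E(t,x)$ and $E(t,y)$ with the
mean of $E(t)$ over this smaller ball gives \eqref{eq:two-point}.

The entries of $\nabla_xE$ are, up to sign, double Riesz transforms of $\rho$.
For $0\le\beta<3$ the weight $(1+\abs y)^{-\beta}$ lies in the Muckenhoupt
class $A_1\subset A_q$. The Riesz transforms and $\Max$ are bounded on $L^q$
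with any $A_q$ weight \cite[Chapter~V]{Stein}. This proves
\eqref{eq:weighted-CZ} for $x=0$ and $L=1$. These operators commute with
translations and dilations, so the same constant works for all $x$ and $L$.
\end{proof}

\subsection{Separation of unfocused characteristics}

For the rest of this section, fix $t>0$, $x\in\R^3$, and a compact set
$S\subset\R^3$ of velocities. For $0\le\tau\le t$, put
$Y(\tau,v):=X(t-\tau;t,x,v)$. Then
\[
 Y(0,v)=x,\qquad \partial_\tau Y(0,v)=-v,\qquad
 \partial_\tau^2Y=E(t-\tau,Y).
\]
The function $\Gamma$ in \eqref{eq:Gamma} is continuous, and it is
nondecreasing in $\tau$. Therefore the sets
\[
 \cG_\tau:=\bigl\{v\in S:\Gamma(\tau,v)\le\tfrac16\bigr\}
\]
are compact and decrease as $\tau$ increases.

\begin{lemma}[Separation]\label{lem:separation}
Let $0<\tau\le t$. For $v,v'\in\cG_\tau$,
\begin{equation}\label{eq:separation}
 \abs{Y(\tau,v)-Y(\tau,v')}\ge\frac\tau2\abs{v-v'}.
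\end{equation}
Consequently, every Borel function $\psi\ge0$ satisfies
\begin{equation}\label{eq:change-variables}
 \int_{\cG_\tau}\psi\bigl(Y(\tau,v)\bigr)\dd v
 \le\frac8{\tau^3}\int_{\R^3}\psi(y)\dd y.
\end{equation}
\end{lemma}

\begin{proof}
Set $a=v-v'$ and $D(\sigma)=Y(\sigma,v)-Y(\sigma,v')$. Since $D(0)=0$ and
$D'(0)=-a$, the number
\[
 N:=\sup_{0<\sigma\le\tau}\frac{\abs{D(\sigma)}}\sigma
\]
is finite. By \eqref{eq:two-point}, for $0\le u\le\tau$,
\[
 \abs{D''(u)}\le Nu\,
 \bigl[g(t-u,Y(u,v))+g(t-u,Y(u,v'))\bigr].
\]
Taylor's formula now gives, for $0<\sigma\le\tau$,
\begin{equation}\label{eq:Taylor}
 \abs{D(\sigma)+\sigma a}
 \le\sigma\int_0^\sigma\abs{D''(u)}\dd u
 \le\sigma N\bigl[\Gamma(\tau,v)+\Gamma(\tau,v')\bigr]
 \le\frac{\sigma N}3.
\end{equation}
Thus $N\le\abs a+N/3$, that is, $N\le3\abs a/2$. Inserting this in
\eqref{eq:Taylor} at $\sigma=\tau$ proves \eqref{eq:separation}.

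It follows that $Y(\tau,\cdot)$ is injective on $\cG_\tau$, with a
$(2/\tau)$-Lipschitz inverse on its image. A Lipschitz map between subsets of
$\R^3$ multiplies Lebesgue measure by at most the cube of its Lipschitz
constant. This gives \eqref{eq:change-variables} for indicator functions, and
hence for all $\psi\ge0$.
\end{proof}

\subsection{The measure of the focused velocities}

\begin{proposition}[Focusing estimate]\label{prop:focusing}
Let $L:[0,t]\to[0,\infty]$ be nondecreasing, and suppose that
$\abs{Y(\tau,v)-x}\le L(\tau)$ for all $v\in S$ and $0\le\tau\le t$. Write
\[
 N_q(\tau):=\norm{g(t-\tau)}_{L^q(B(x,L(\tau)))}.
\]
Then, for $0<\tau_0\le t$ and $1<p\le2$,
\begin{equation}\label{eq:focusing}
\begin{aligned}
 \int_Sf(t,x,v)\dd v\le\frac{8A}{t^3}
 &+C_*F\left(\int_0^{\tau_0}\tau^{-1/2}N_2(\tau)\dd\tau\right)^2\\
 &+C_*F\left(\int_{\tau_0}^t\tau^{1-3/p}N_p(\tau)\dd\tau\right)^p.
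\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Since $f$ is constant along characteristics,
$f(t,x,v)\le\sup_uf_0(Y(t,v),u)$. Hence \eqref{eq:change-variables} gives
\[
 \int_{\cG_t}f(t,x,v)\dd v\le8At^{-3}.
\]
The remaining set $\cB:=S\setminus\cG_t$ contributes at most $F\abs\cB$.
To estimate its measure, define
\[
 k(\tau,v):=\tau\,g\bigl(t-\tau,Y(\tau,v)\bigr)\one_{\cG_\tau}(v).
\]
Applying \eqref{eq:change-variables} to
$\psi=g(t-\tau)^q\one_{B(x,L(\tau))}$, we find
\begin{equation}\label{eq:k-norm}
 \norm{k(\tau,\cdot)}_{L^q(\R^3_v)}\le8^{1/q}\tau^{1-3/q}N_q(\tau).
\end{equation}

Let $v\in\cB$. By continuity and monotonicity of $\Gamma(\cdot,v)$, the set
$\{\tau:v\in\cG_\tau\}$ is an interval $[0,\tau_v]$, and
$\Gamma(\tau_v,v)=1/6$. Therefore
\[
 \int_0^tk(\tau,v)\dd\tau=\Gamma(\tau_v,v)=\frac16.
\]
At least one of the integrals of $k(\cdot,v)$ over $[0,\tau_0]$ and
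$[\tau_0,t]$ is thus no smaller than $1/12$. Chebyshev's inequality yields
\[
 \abs\cB\le
 12^2\norm{\int_0^{\tau_0}k(\tau,\cdot)\dd\tau}_{L^2_v}^2
 +12^p\norm{\int_{\tau_0}^tk(\tau,\cdot)\dd\tau}_{L^p_v}^p.
\]
Minkowski's integral inequality and \eqref{eq:k-norm} complete the proof.
\end{proof}

Unless another choice is specified, we take
$S=\{v:(x,v)\in\supp f(t)\}$. The left-hand side of \eqref{eq:focusing} is
then $\rho(t,x)$. The choice $L\equiv\infty$ is always allowed. For this $S$,
so is $L(\tau)=Q\tau$ whenever $Q\ge\sup_{s\le t}R_f(s)$.

\section{Closing the density estimate}\label{sec:closing}

This section proves the following self-improving bound and then deduces
Theorem~\ref{thm:main}.

\begin{proposition}[Sublinear density inequality]\label{prop:sublinear}
Let $t>0$ and $r>0$, and suppose that
\begin{equation}\label{eq:past-bound}
 \norm{\rho(s)}_{L^\infty}\le r\,(t/s)^3\qquad\text{for }0<s\le t.
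\end{equation}
Then
\[
 \norm{\rho(t)}_{L^\infty}\le8At^{-3}+C_*MFr^{1/2}.
\]
\end{proposition}

\begin{proof}
We apply Proposition~\ref{prop:focusing} at an arbitrary point $x$, with
$L\equiv\infty$ and $p=6/5$. Write $s=t-\tau$. By \eqref{eq:weighted-CZ} with
$\beta=0$, mass conservation, and \eqref{eq:past-bound},
\[
 N_2(\tau)\le C_*M^{1/2}r^{1/2}(t/s)^{3/2},\qquad
 N_{6/5}(\tau)\le C_*M^{5/6}r^{1/6}(t/s)^{1/2}.
\]
The substitution $\sigma=t\tau/(t-\tau)$ maps $(0,t)$ onto $(0,\infty)$, and
$\dd\sigma=(t/s)^2\dd\tau$. Hence
\[
 \tau^{-1/2}(t/s)^{3/2}\dd\tau=\sigma^{-1/2}\dd\sigma,\qquad
 \tau^{-3/2}(t/s)^{1/2}\dd\tau=\sigma^{-3/2}\dd\sigma.
\]
Choose $\tau_0\in(0,t)$ corresponding to $\sigma_0=r^{-1/2}$. The short-time
term in \eqref{eq:focusing} is then at most
\[
 C_*FMr\left(\int_0^{\sigma_0}\sigma^{-1/2}\dd\sigma\right)^2
 \le C_*FMr\sigma_0=C_*FMr^{1/2}.
\]
Since $1-3/p=-3/2$, the long-time term is at most
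\[
 C_*FMr^{1/5}\left(\int_{\sigma_0}^\infty\sigma^{-3/2}\dd\sigma\right)^{6/5}
 \le C_*FMr^{1/5}\sigma_0^{-3/5}=C_*FMr^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $b(t):=At^{-3}+M^2F^2$. Fix a finite time $T>0$ and set
\[
 K:=\sup_{0<t\le T}\frac{\norm{\rho(t)}_{L^\infty}}{b(t)}.
\]
This number is positive and finite. For $0<s\le t$ we have
$b(s)\le(t/s)^3b(t)$, so \eqref{eq:past-bound} holds with $r=Kb(t)$ for each
$t\le T$. Since $MF\le b(t)^{1/2}$, Proposition~\ref{prop:sublinear} gives
\[
 \norm{\rho(t)}_{L^\infty}\le\bigl(8+C_*K^{1/2}\bigr)b(t),
 \qquad 0<t\le T.
\]
Therefore $K\le8+C_*K^{1/2}$, and $K$ is bounded by an absolute constant. As
$T$ is arbitrary, this proves \eqref{eq:main-density}. The field bound
\eqref{eq:main-field} follows from \eqref{eq:E-interpolation}. Finally, $\rho$
and $E$ are bounded near $t=0$, which gives \eqref{eq:main-uniform}.
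\end{proof}

\begin{remark}[Global existence]
The argument applies to every $T$ below the maximal existence time of the
local classical solution. It shows that $E$ is bounded up to that time, so
$R_f$ grows at most linearly. Batt's continuation criterion
\cite{Batt,ReinSurvey} says that a solution with bounded velocity support on a
finite interval can be continued. We thus obtain another proof of global
existence, in which conservation of energy is not used.
\end{remark}

\begin{remark}[Several species]
Suppose that finitely many densities $f_i\ge0$ are transported with
accelerations $c_iE$, where $E$ is generated by $\sum_ie_i\rho_i$ and
$c_i,e_i\in\R$. Proposition~\ref{prop:focusing} applies to each $f_i$ with
$\abs{c_i}g$ in place of $g$, and $\norm g_{L^q}$ is controlled by
$\norm{\sum_i\rho_i}_{L^q}$. Hence Theorem~\ref{thm:main} holds for
$\sum_i\rho_i$ and $E$, with $A$, $M$, and $F$ summed over the species and
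with a constant depending on the numbers $c_i,e_i$.
\end{remark}

\section{A localized density estimate}\label{sec:local}

We now replace the total mass in Theorem~\ref{thm:main} by the weighted local
mass
\[
 \fm_\theta(t,x;L):=\int_{\R^3}\rho(t,y)
 \left(1+\frac{\abs{y-x}}L\right)^{-\theta}\dd y.
\]
Set $\bar\rho:=\sup_{t\ge0}\norm{\rho(t)}_{L^\infty}$, which is finite by
Theorem~\ref{thm:main}, and fix
\[
 C_1:=\max\bigl\{2\bar\rho,\ 4\bar\rho^{1/2},\ 256A\bigr\}.
\]

\begin{proposition}[Small local mass implies small density]\label{prop:local}
For each $0<\theta<1$ there is $\eps_\theta>0$, depending only on $\theta$,
with the following property. Let $t\ge0$, $x\in\R^3$, $h>0$, and
$Q\ge\sup_{s\le t}R_f(s)$. If
\begin{equation}\label{eq:local-smallness}
 Fh\,\fm_\theta(t,x;Qh)\le\eps_\theta,
\end{equation}
then
\begin{equation}\label{eq:local-bound}
 \rho(t,x)\le\max\left\{\frac1{h^2},\frac{C_1}{1+t}\right\}.
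\end{equation}
\end{proposition}

\begin{proof}
The left-hand side of \eqref{eq:local-smallness} increases with $h$. After
decreasing $h$, we may therefore assume that $h^{-2}\ge C_1/(1+t)$. Write
$\fm=\fm_\theta(t,x;Qh)$, and suppose for contradiction that
$\rho(t,x)>h^{-2}$. Then $\bar\rho>C_1/(1+t)$, and so $t\ge1$.

\smallskip
\emph{Step 1: selection of a weighted maximum.}
For $0\le s\le t$ and $y\in\R^3$, define
\[
 \omega(s,y):=1+\frac{t-s}h+\frac{\abs{y-x}}{Qh}.
\]
Along a characteristic of the support, $\omega(s,X(s))$ is nonincreasing
because $\abs V\le Q$. Consequently,
\begin{equation}\label{eq:cone-mass}
 \int\rho(s,y)\,\omega(s,y)^{-\theta}\dd y\le\fm,\qquad 0\le s\le t.
\end{equation}
Let $(t_1,x_1)$ maximize $\rho\,\omega^{-2}$ on $[0,t]\times\R^3$, and put
\[
 r:=\rho(t_1,x_1),\qquad \omega_1:=\omega(t_1,x_1),\qquad h_1:=r^{-1/2}.
\]
Since $r\omega_1^{-2}\ge\rho(t,x)>h^{-2}$, we have
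\begin{equation}\label{eq:h1}
 h_1\le\omega_1h_1<h.
\end{equation}
It follows that
\[
 t-t_1\le h\omega_1\le h^2\bar\rho^{1/2}
 \le\frac{\bar\rho^{1/2}(1+t)}{C_1}\le\frac t2.
\]
Using also $r>h^{-2}\ge C_1/(1+t)$, we obtain
\begin{equation}\label{eq:free-small}
 \frac{8A}{t_1^3}\le\frac{64A}{t^3}\le\frac{128A}{1+t}\le\frac r2.
\end{equation}

\smallskip
\emph{Step 2: the tidal field in the backward cone.}
For $0\le\tau\le t_1$, set
\[
 \tom(\tau,y):=1+\frac\tau{h_1}+\frac{\abs{y-x_1}}{Qh_1}.
\]
The triangle inequality and \eqref{eq:h1} give
$\omega(t_1-\tau,y)\le\omega_1\tom(\tau,y)$. The choice of $(t_1,x_1)$ and
\eqref{eq:cone-mass} therefore imply
\begin{equation}\label{eq:recentered}
 \rho(t_1-\tau,y)\le r\,\tom(\tau,y)^2,\qquad
 \int\rho(t_1-\tau,y)\,\tom(\tau,y)^{-\theta}\dd y\le\omega_1\fm.
\end{equation}
Let
\[
 p:=1+\frac{1-\theta}8,\qquad q\in\{p,2\},\qquad
 \beta_q:=2(q-1)+\theta<3.
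\]
For fixed $\tau$, the function $\tom(\tau,y)$ is a constant multiple of
$1+\abs{y-x_1}/(Qh_1+Q\tau)$. Thus \eqref{eq:weighted-CZ} holds with the
weight $\tom^{-\beta_q}$. Moreover, $\tom\le1+2\tau/h_1$ on $B(x_1,Q\tau)$.
Writing $C_\theta$ for constants that depend only on $\theta$, we deduce from
\eqref{eq:recentered} that
\begin{equation}\label{eq:cone-g}
\begin{aligned}
 \int_{B(x_1,Q\tau)}g(t_1-\tau,y)^q\dd y
 &\le C_\theta\left(1+\frac\tau{h_1}\right)^{\beta_q}
 \int\rho(t_1-\tau,y)^q\,\tom(\tau,y)^{-\beta_q}\dd y\\
 &\le C_\theta\left(1+\frac\tau{h_1}\right)^{\beta_q}r^{q-1}\omega_1\fm.
\end{aligned}
\end{equation}

\smallskip
\emph{Step 3: the focusing estimate.}
Apply Proposition~\ref{prop:focusing} at $(t_1,x_1)$, with $L(\tau)=Q\tau$
and $\tau_0=\min\{h_1,t_1\}$. By \eqref{eq:cone-g} with $q=2$, the short-time
term is at most $C_\theta Fh_1r\omega_1\fm$. The long-time term vanishes if
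$t_1\le h_1$. Otherwise it is at most
\[
 C_\theta Fr^{p-1}\omega_1\fm
 \left(\int_{h_1}^\infty\tau^{1-3/p}
 \Bigl(\frac\tau{h_1}\Bigr)^{\beta_p/p}\dd\tau\right)^p
 \le C_\theta Fr^{p-1}\omega_1\fm\,h_1^{2p-3}
 =C_\theta Fh_1r\omega_1\fm.
\]
The integral converges because $2p+\beta_p=2+4(p-1)+\theta<3$. Combining these
bounds with \eqref{eq:free-small}, \eqref{eq:h1}, and
\eqref{eq:local-smallness}, we find
\[
 r\le\frac r2+C_\theta rF\omega_1h_1\fm
 \le\left(\frac12+C_\theta\eps_\theta\right)r.
\]
This is impossible if $\eps_\theta$ is small enough.
\end{proof}

\section{Velocity support and long-time consequences}\label{sec:velocity}

Fix $T>0$ and set $Q:=\sup_{0\le t\le T}R_f(t)$. In proving
Theorem~\ref{thm:velocity} we may assume that
\begin{equation}\label{eq:regime}
 Q\ge Q_*,\qquad T\le Q^{13/3},
\end{equation}
where $Q_*\ge\max\{1,2R_f(0)\}$ is a large constant depending on $f_0$.
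Constants below are independent of $T$ and $Q$.

For $P>0$, let $\Delta(P)$ be the infimum of the lengths of the closed
intervals in $[0,T]$ on which the speed of some characteristic of the support
takes both values $P/2$ and $P$. If there is no such interval, set
$\Delta(P)=\infty$. This is a variant of the adaptive time scales in
\cite{PallardKRM,ChenLi,WangGrowth}. Since the field is uniformly bounded,
\begin{equation}\label{eq:Delta-base}
 \Delta(P)\ge cP.
\end{equation}
The main step of this section improves this lower bound each time the speed
is multiplied by four.

\begin{proposition}[Gain in the acceleration time]\label{prop:Delta}
Assume \eqref{eq:regime}. For $4^{-19}Q\le P\le Q$,
\[
 \Delta(P)\ge c\min\bigl\{Q^{13/3},\,Q^{1/6}\Delta(P/4)\bigr\}.
\]
\end{proposition}

From now on, $\theta:=25/26$ and $\eps:=\eps_\theta$. By \eqref{eq:regime},
$T^{1-\theta}\le Q^{1/6}$.

\subsection{The impulse on a fast characteristic}

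\begin{lemma}[Impulse estimate]\label{lem:impulse}
Assume \eqref{eq:regime}, and let $4^{-19}Q\le P\le Q$. Let $J\subset[0,T]$
be a closed interval with $\abs J<\Delta(P/4)$. Suppose that a characteristic
$(X_*,V_*)$ satisfies $V_*\cdot e\ge P/2$ on $J$ for a fixed unit vector $e$.
Then
\[
 \int_J\abs{E(t,X_*(t))}\dd t\le C\bigl(Q^{-10/3}\abs J+Q^{5/6}\bigr).
\]
\end{lemma}

\begin{proof}
Call a characteristic of the support \emph{slow} if its speed is at most $P/8$
at the left endpoint of $J$. For $t\in J$, write
$\rho=\rho_{\rm s}+\rho_{\rm f}$, where $\rho_{\rm s}$ is the density carried
by the slow characteristics. By \eqref{eq:kinetic}, there is $C_2=C_2(f_0)$
such that
\begin{equation}\label{eq:fast-mass}
 \int\rho_{\rm f}(t,y)\dd y\le C_2Q^{-2},\qquad t\in J.
\end{equation}
Since $\abs J<\Delta(P/4)$, a slow characteristic $(X,V)$ has speed less than
$P/4$ throughout $J$. The function $(X_*-X)\cdot e$ therefore increases at
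rate at least $P/4$. If $t_0\in J$ minimizes its absolute value, then
\begin{equation}\label{eq:crossing}
 \abs{X_*(t)-X(t)}\ge\frac P4\abs{t-t_0}\ge cQ\abs{t-t_0},\qquad t\in J.
\end{equation}
We split the field at the distance $\ell:=Q^{2/3}$.

\smallskip
\emph{The far field.}
By \eqref{eq:crossing}, each slow characteristic satisfies
\[
 \int_J\min\bigl\{\ell^{-2},\abs{X_*-X}^{-2}\bigr\}\dd t
 \le\frac C{Q\ell}\le C.
\]
Integrating over these characteristics and using \eqref{eq:fast-mass} for the
others, we obtain
\begin{equation}\label{eq:far}
 \int_J\int_{\abs{y-X_*(t)}>\ell}
 \frac{\rho(t,y)}{\abs{y-X_*(t)}^2}\dd y\dd t
 \le C+CQ^{-10/3}\abs J.
\end{equation}

\smallskip
\emph{The near field.}
The ball $B(X_*(t),\ell)$ contributes at most $\ell\varrho(t)$ to
$\abs{E(t,X_*(t))}$, where
\[
 \varrho(t):=\max_{y\in B(X_*(t),\ell)}\rho(t,y).
\]
It remains to prove
\begin{equation}\label{eq:near}
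 \int_J\varrho(t)\dd t\le C\bigl(Q^{-4}\abs J+Q^{1/6}\bigr).
\end{equation}
For $h\ge1$, put
\[
 n_h(t):=\int\rho_{\rm s}(t,y)
 \left(1+\frac{\abs{y-X_*(t)}}{Qh}\right)^{-\theta}\dd y.
\]
Along a slow characteristic, the weight in this integral is at most
$Ch^\theta\abs{t-t_0}^{-\theta}$ by \eqref{eq:crossing}. Hence
\begin{equation}\label{eq:nh}
 \int_Jn_h(t)\dd t\le Ch^\theta T^{1-\theta}\le Ch^\theta Q^{1/6}.
\end{equation}
Because $\ell\le Qh$, moving the center of the weight by at most $\ell$
changes it by a factor of at most two. Thus
\[
 \fm_\theta(t,y;Qh)\le C_2Q^{-2}+2n_h(t)
 \qquad\text{for }y\in B(X_*(t),\ell).
\]

Set $h_*:=\eps Q^2/(2FC_2)$, and take $Q_*$ so large that $h_*\ge1$. Let
\[
 J':=\bigl\{t\in J:\varrho(t)>C_1/(1+t)\bigr\}.
\]
Suppose that $1\le h\le h_*$, $t\in J'$, and $\varrho(t)>h^{-2}$. By
Proposition~\ref{prop:local}, condition \eqref{eq:local-smallness} fails at
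some point of $B(X_*(t),\ell)$. Since $FhC_2Q^{-2}\le\eps/2$, this forces
$4Fh\,n_h(t)>\eps$. Chebyshev's inequality and \eqref{eq:nh}, with
$h=\lambda^{-1/2}$, give
\[
 \abs{\{t\in J':\varrho(t)>\lambda\}}
 \le C\lambda^{-(1+\theta)/2}Q^{1/6},
 \qquad h_*^{-2}\le\lambda\le1.
\]
For $\lambda>1$ the same measure is at most $CQ^{1/6}$, and it vanishes when
$\lambda\ge\bar\rho$. Since $(1+\theta)/2<1$, integration in $\lambda$ yields
\[
 \int_{J'}\varrho(t)\dd t\le h_*^{-2}\abs J+CQ^{1/6}.
\]
The integral over $J\setminus J'$ is at most $C_1\log(1+T)\le CQ^{1/6}$. This
proves \eqref{eq:near}. Multiplying by $\ell$ and adding \eqref{eq:far}
finishes the proof.
\end{proof}

\subsection{Iteration of the acceleration time}

\begin{proof}[Proof of Proposition~\ref{prop:Delta}]
There is nothing to prove if $\Delta(P)=\infty$. Otherwise, consider any
characteristic $(X_*,V_*)$ of the support and any $t_1,t_2\in[0,T]$ with
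$\abs{V_*(t_1)}=P$ and $\abs{V_*(t_2)}=P/2$. Put $e=V_*(t_1)/P$. Move from
$t_1$ towards $t_2$ until $V_*\cdot e$ first equals $P/2$. This defines a
closed interval $I$ with $\abs I\le\abs{t_1-t_2}$ such that
\[
 V_*\cdot e\ge\frac P2\quad\text{on }I,\qquad
 \int_I\abs{E(t,X_*(t))}\dd t\ge\frac P2.
\]
Divide $I$ into at most $1+\abs I/\Delta(P/4)$ intervals, each of length less
than $\Delta(P/4)$. Summing Lemma~\ref{lem:impulse} over them gives
\[
 cQ\le\frac P2\le CQ^{-10/3}\abs I
 +CQ^{5/6}\left(1+\frac{\abs I}{\Delta(P/4)}\right).
\]
If $Q_*$ is large, the term $CQ^{5/6}$ can be absorbed on the left. Therefore
\[
 \abs{t_1-t_2}\ge\abs I\ge c\min\bigl\{Q^{13/3},Q^{1/6}\Delta(P/4)\bigr\},
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:velocity}]
Assume \eqref{eq:regime}, and set $P_k=4^{k-20}Q$ for $0\le k\le20$. By
\eqref{eq:Delta-base}, $\Delta(P_0)\ge cQ$. Proposition~\ref{prop:Delta} and
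induction give
\[
 \Delta(P_k)\ge cQ^{1+k/6},\qquad 0\le k\le20.
\]
In particular, $\Delta(Q)\ge cQ^{13/3}$. On the other hand, by compactness
some characteristic of the support attains the speed $Q$ in $[0,T]$, and its
initial speed is at most $Q/2$. Hence $\Delta(Q)\le T$, and so
$Q\le CT^{3/13}$. If \eqref{eq:regime} fails, then
$Q\le\max\{Q_*,T^{3/13}\}$. In either case \eqref{eq:velocity} follows.
\end{proof}

\subsection{Localization and uniform dispersion}

\begin{proof}[Proof of Corollary~\ref{cor:dispersion}]
(i) Let $t\ge1$, and let $m$ be the mass in $B(x,\sqrt t)$ at time $t$. By
Theorem~\ref{thm:velocity}, we may use $Q=Ct^{3/13}$ in
Proposition~\ref{prop:local}. Choose
\[
 h:=\min\left\{\frac{\eps}{2Fm},\ \kappa t^{1/8}\right\},
 \qquad 0<\kappa\le1,
\]
where the first entry is $\infty$ if $m=0$. Splitting the weighted mass at
the radius $\sqrt t$ gives
\[
 Fh\,\fm_\theta(t,x;Qh)
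 \le Fhm+FMh\left(\frac{Qh}{\sqrt t}\right)^\theta
 \le\frac\eps2+C\kappa\,t^{(13-15\theta)/104}.
\]
The last exponent is negative. Thus \eqref{eq:local-smallness} holds if
$\kappa=\kappa(f_0)$ is small, and \eqref{eq:local-bound} proves (i).

(ii) Uniform decay of $\rho$ clearly implies \eqref{eq:vanishing}.
Conversely, assume \eqref{eq:vanishing}. By Theorem~\ref{thm:main} and
\eqref{eq:weighted-CZ}, $\norm{g(t)}_{L^{6/5}}\le C$. With $p=6/5$, the
long-time term in \eqref{eq:focusing} is therefore at most $C\tau_0^{-3/5}$,
for any $S$.

Next, \eqref{eq:vanishing} shows that the mass in balls of any fixed radius
tends to zero, uniformly in the center. Using \eqref{eq:weighted-CZ} with
$q=2$ and $\beta=1$, and the finiteness of the total mass, we find for every
fixed $L_0>0$ that
\begin{equation}\label{eq:g-vanishing}
 \sup_x\norm{g(t)}_{L^2(B(x,L_0))}^2
 \le C\bar\rho\,\sup_x\int\rho(t,y)
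 \left(1+\frac{\abs{y-x}}{L_0}\right)^{-1}\dd y\longrightarrow0.
\end{equation}
Fix $P>0$ and put $\rho_P:=\int_{\abs v\le P}f\dd v$. Apply
Proposition~\ref{prop:focusing} with $S=B(0,P)$. Since $E$ is uniformly
bounded, we can take $L(\tau)=P\tau+C\tau^2$. For fixed $\tau_0$,
\eqref{eq:g-vanishing} makes the short-time term tend to zero, uniformly in
$x$. Hence
\[
 \limsup_{t\to\infty}\norm{\rho_P(t)}_{L^\infty}\le C\tau_0^{-3/5}.
\]
Letting $\tau_0\to\infty$ shows that $\norm{\rho_P(t)}_{L^\infty}\to0$. By
\eqref{eq:kinetic},
\[
 \norm{\rho(t)}_{L^2}^2\le M\norm{\rho_P(t)}_{L^\infty}+C\bar\rho P^{-2}.
\]
Since $P$ is arbitrary, $\norm{\rho(t)}_{L^2}\to0$, and thus
$\norm{g(t)}_{L^2}\to0$.

Finally, apply Proposition~\ref{prop:focusing} to all velocities in the
support, with $L\equiv\infty$. The short-time term again tends to zero, so
$\limsup_{t\to\infty}\norm{\rho(t)}_{L^\infty}\le C\tau_0^{-3/5}$ for every
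$\tau_0$. This proves uniform decay of $\rho$, and
\eqref{eq:E-interpolation} gives that of $E$.
\end{proof}

\begin{remark}[Origin of the exponent]
The energy allows a mass $m$ of order $Q^{-2}$ to travel at speeds of order
$Q$. At the density $m^2$ permitted by Proposition~\ref{prop:local}, this mass
produces a field of size $m^{5/3}=Q^{-10/3}$. Such a field needs a time
$Q^{13/3}$ to change a velocity by $Q$. Our proof uses no cancellation in the
force exerted by matter that travels with the particle.
\end{remark}

\begin{remark}[Logical dependencies]
Theorem~\ref{thm:main} rests on the local classical theory and on the
unweighted $L^q$ bounds for the maximal function and the Riesz transforms.
Theorem~\ref{thm:velocity} and Corollary~\ref{cor:dispersion} also use the
weighted versions of these bounds and the kinetic-energy estimate
\eqref{eq:kinetic}. The selection of a weighted maximum in
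Section~\ref{sec:local} is the usual point-picking device of regularity
theory, and the crossing bound \eqref{eq:crossing} goes back to
\cite{Pfaffelmoser,SchaefferGlobal}. No earlier growth or decay estimate is
used.
\end{remark}

\end{document}
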